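# Universality for Wigner matrices under minimal moment assumptions: two moments locally, four globally

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the bulk eigenvectors of a Wigner matrix are completely delocalized and asymptotically jointly Gaussian as soon as the entries have finite variance. Under the same assumption we prove the Wigner–Dyson–Mehta conjecture at fixed energy. We also show that the global eigenvector process studied by Benaych-Georges converges if and only if the fourth moment is finite. We compute its limit and prove his conjectured criterion for that limit to be the bivariate Brownian bridge.

## 1. Introduction

A *Wigner matrix* is a self-adjoint $n\times n$ matrix $H=n^{-1/2}(\xi_{ij})$ with independent entries on and above the diagonal, subject to the following conditions.

- The $\xi_{ij}$, $i<j$, are copies of a fixed variable $\xi$ with $\mathbb E\xi=0$ and $\mathbb E|\xi|^2=1$. Either $\xi$ is real ($\beta=1$), or it is complex with $\mathbb E\xi^2=0$ ($\beta=2$).
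- The $\xi_{ii}$ are copies of a fixed centered real variable of variance $\sigma^2<\infty$.

Let $\lambda_1\le\dots\le\lambda_n$ be the eigenvalues and $U=(u_1,\dots,u_n)$ any measurable choice of orthonormal eigenvectors. Put $\mu_4=\mathbb E|\xi|^4\in[1,\infty]$. Write $\rho$, $m_{sc}$ and $\gamma_t$ for the density, Stieltjes transform and $t$-quantile of the semicircle law.

For the GOE and GUE, $U$ can be taken Haar distributed. We ask which moment assumptions make $U$ behave like a Haar matrix in general.

### 1.1 Previous results

**Global eigenvector statistics.** Let
$$B_n(s,t)=\sqrt{\beta/2}\sum_{i\le ns,\ j\le nt}\big(|u_j(i)|^2-1/n\big),\qquad s,t\in[0,1].$$
For Haar matrices, Donati-Martin and Rouault [DR] proved convergence to the bivariate Brownian bridge, whose covariance is $(s\wedge s'-ss')(t\wedge t'-tt')$. Following a question of Chafaï, Benaych-Georges [BG] proved the same for Wigner matrices whose entries have a density, all moments finite, and twelve off-diagonal and ten diagonal moments equal to the Gaussian ones. He conjectured that matching the moments of orders 1, 2 and 4 is necessary and sufficient. Related results treat a one-parameter process [BPZ], heavy tails [BGG], and regular test functions [CES1].

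**Local eigenvector statistics.** Gaussianity of bulk eigenvectors was proved under four-moment matching in [KY1, TV2]. Bourgade and Yau [BY] removed the matching, and Marcinek and Yau [MY] obtained joint Gaussianity. See [BHY] for sparse graphs and [Q1, Q2] for recent quantitative results. To my knowledge, all such results for Wigner matrices assume high moments.

**Local eigenvalue statistics.** Bulk universality was established in a series of works including [ESY, TV1, BEYY]. The moment assumption was lowered to $4+\varepsilon$ in [EKYY]. Aggarwal [A] lowered it to $2+\varepsilon$, allowing variance profiles, and also proved bulk delocalization. He raised the finite-variance case in [A, Remark 1.4]. That case was known for complex matrices with a Gaussian component of order one [J].

### 1.2 New results

An event is *overwhelming* if its probability is at least $1-n^{-D}$ for every $D$ and all large $n$.

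**Theorem 1 (finite variance suffices locally).** Let $H$ be any Wigner matrix, and fix $\kappa,\varepsilon>0$.

**(a)** Let $x$ be a deterministic unit vector. With overwhelming probability,
$$n^{-1}\operatorname{Tr}(H-E-i\eta)^{-1}=m_{sc}(E+i\eta)+o(1)$$
uniformly for $|E|\le2-\kappa$ and $n^{-1+\varepsilon}\le\eta\le1$, and every unit eigenvector $u$ with eigenvalue in $[-2+\kappa,2-\kappa]$ satisfies $|\langle x,u\rangle|^2\le n^{-1+\varepsilon}$.

**(b)** Fix $r,r'$. Let $x_1,\dots,x_r$ be deterministic orthonormal vectors, real if $\beta=1$, and let $k_1<\dots<k_{r'}$ be indices in $[\kappa n,(1-\kappa)n]$. Multiply the eigenvectors by independent uniform signs ($\beta=1$) or phases ($\beta=2$). Then $(\sqrt n\langle x_l,u_{k_j}\rangle)_{l,j}$ converges in law to an array of independent standard real, respectively complex, Gaussians.

**(c)** For every $E\in(-2,2)$, $k\ge1$ and $f\in C_c(\mathbb R^k)$,
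$$\mathbb E\sum_{a_1,\dots,a_k\text{ distinct}}f\big(n\rho(E)(\lambda_{a_1}-E),\dots,n\rho(E)(\lambda_{a_k}-E)\big)$$
has the same limit as for the GOE, respectively GUE.

The exponent two cannot be lowered in (b), since Lévy matrices have non-Gaussian eigenvectors [ALM].

**Theorem 2 (the fourth moment is the global threshold).**

**(a)** If $\mu_4<\infty$, then $B_n$ converges in law in the Skorokhod space $D([0,1]^2)$ to a continuous centered Gaussian field with covariance $(s\wedge s'-ss')\mathcal K(t,t')$. Here
$$\mathcal K(t,t')=t\wedge t'-tt'+\Big(\frac{\beta\sigma^2}2-1\Big)A_1(t)A_1(t')+\frac\beta2(\mu_4-4+\beta)A_2(t)A_2(t'),$$
with $A_1(t)=(4-\gamma_t^2)^{3/2}/(6\pi)$ and $A_2(t)=\gamma_t(4-\gamma_t^2)^{3/2}/(8\pi)$.

**(b)** If $\mu_4=\infty$, then $\sup|B_n|\to\infty$ in probability.

Consequently, $B_n$ converges to the bivariate Brownian bridge if and only if $\sigma^2=2/\beta$ and $\mu_4=4-\beta$.

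This proves the conjecture of [BG]. The description of the limit in [BG, Theorem 2.3] omits the dependence on $\sigma^2$, which is already visible in $\sum_{i\le ns}(H_{ii}-n^{-1}\operatorname{Tr}H)$.

### 1.3 Method

There are three main ideas.

1. Under finite variance, the large entries cannot be discarded with a polynomially small error. We condition on them and retain them exactly, as a deterministic deformation of arbitrary norm. Separating large and small entries is an idea of [EKYY, A, ALY]. Our local law for the deformed matrix alternately adds and removes a Gaussian component, as in the zigzag method [CES2], and uses the interpolation of [KY2].

2. We prove that a small Gaussian component makes the law of $U$ almost invariant, in total variation, under rotations of neighbouring eigenvectors. This follows from the exact identity (4.2) and replaces the eigenvector moment flow of [BY, MY]. We then remove the Gaussian component by comparison, in the spirit of [TV1, BHY].

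3. Permutation invariance turns $B_n$ into a process of sampling without replacement. Tightness then needs only an $\ell^2$ bound on the diagonal of the resolvent. Exchangeability is used for a related purpose in [BHY].

Besides classical results, we quote two theorems: fixed energy universality for Dyson Brownian motion [LSY], for Theorem 1(c) only, and simplicity of the spectrum [TV3], for Theorem 2(a) only.

### 1.4 Notation

Write $\operatorname{tr}=n^{-1}\operatorname{Tr}$, $z=E+i\eta$, $G=(H-z)^{-1}$, $g=\operatorname{tr}G$ and $G_{xy}=\langle x,Gy\rangle$. Superscripts and primes on $H$ are inherited by $G$ and $g$. Put
$$\mathcal D(\kappa,\eta_0)=\{z\in\mathbb C^+:|E|\le2-\kappa,\ \eta_0\le\eta\le1/\kappa\}.$$
*Bulk* energies and indices are those in $[-2+\kappa,2-\kappa]$ and $[\kappa n,(1-\kappa)n]$, for arbitrary fixed $\kappa$. Constants may depend on $\kappa$.

We write $X\prec Y$ if $|X|\le n^\varepsilon Y$ is overwhelming for every $\varepsilon>0$. When $Y\ge n^{-C}$ is deterministic and $X$ has polynomially bounded moments, this relation passes to conditional expectations.

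We often use the Ward identity $\|Gx\|^2=\|G^*x\|^2=\operatorname{Im}G_{xx}/\eta$. We also use the following consequence of the Schwarz–Pick inequality $|f'|\le\operatorname{Im}f/\eta$.

**(H)** If $f:\mathbb C^+\to\mathbb C^+$ is holomorphic and $\eta<\eta'$, then $|f|$ and $\operatorname{Im}f$ change by a factor at most $\eta'/\eta$ between $E+i\eta$ and $E+i\eta'$.

## 2. Conditioning on the large entries

### 2.1 The deformed model

Set $q=n^{1/4}$. An *environment* is a deterministic sequence $(A,\Omega)$ with two properties:

- $A$ is self-adjoint, real if $\beta=1$, and its empirical spectral law converges weakly to $\delta_0$;
- $\Omega\subset\{1,\dots,n\}^2$ is symmetric, contains the diagonal, and has at most $n/q$ elements in each row.

A self-adjoint random matrix $W$, real if $\beta=1$, is *admissible* if:

- its entries on and above the diagonal are independent and centered;
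- $\mathbb E|W_{ij}|^k\le C_kn^{-1}q^{2-k}$ for all $k\ge2$;
- for $i<j$ outside $\Omega$, the vectors $\sqrt nW_{ij}\in\mathbb R^\beta$ have a common covariance matrix $\Sigma=\Sigma_n\to I/\beta$.

An estimate proved for all such sequences holds uniformly over any family with common constants and rates of convergence. To see this, choose a worst member for each $n$.

For a Wigner matrix, let $\Omega$ consist of the diagonal and the positions where $|\xi_{ij}|>q$. Let $\mathcal F$ be generated by $\Omega$ and the entries in $\Omega$, and put
$$A=\mathbb E[H\mid\mathcal F],\qquad W=H-A.$$
Given $\mathcal F$, the matrix $W$ is admissible: it vanishes on $\Omega$, and its other entries are centered copies of $n^{-1/2}\xi$ conditioned on $|\xi|\le q$.

The entries of $A$ are independent up to symmetry and centered. Also $n\mathbb E|A_{12}|^2\to0$ and $n\mathbb EA_{11}^2=\sigma^2$. Hence
$$\mathbb E\operatorname{tr}A^2\to0,\qquad \sup_{\|x\|=1}\mathbb E\|Ax\|^2\to0.\tag{2.1}$$
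By interlacing, changing one row and column changes $\operatorname{tr}[A^2(1+A^2)^{-1}]$ by $O(1/n)$. The bounded differences inequality therefore bounds this trace by a deterministic $o(1)$ with overwhelming probability. The row bound on $\Omega$ is overwhelming by Chernoff's inequality, since $\mathbb P(|\xi|>q)\le q^{-2}$.

We may thus work, through Section 5, with $H=A+W$ for an environment and an admissible $W$. For Theorem 1(b), (2.1) lets us assume in addition that $\|Ax_l\|\to0$.

### 2.2 The deterministic approximation

Let $v=\operatorname{Tr}\Sigma$ and $g_A(w)=\operatorname{tr}(A-w)^{-1}$. For $z\in\mathbb C^+$, the equation
$$\omega-vg_A(\omega)=z$$
has a unique solution $\omega(z)\in\mathbb C^+$ [Bia]. Put $M=(A-\omega)^{-1}$ and $m=\operatorname{tr}M$.

We have $v\to1$, and $g_A(w)\to-1/w$ locally uniformly on $\mathbb C^+$. For $z\in\mathcal D(\kappa,0)$, the function $w+1/w-z$ has the simple zero $-1/m_{sc}(z)$, which stays in a compact subset of $\mathbb C^+$. Rouché's theorem and implicit differentiation give, uniformly on this domain,
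$$\omega=-1/m_{sc}+o(1),\quad m=m_{sc}+o(1),\quad \|M\|+\|\partial_zM\|+\|\partial_vM\|\le C.\tag{2.2}$$
In particular $\operatorname{Im}m\ge c$. Since $\omega Mx=-x+MAx$,
$$M_{xx}=m_{sc}+o(1)\quad\text{if }\|x\|=1\text{ and }\|Ax\|\to0.\tag{2.3}$$

### 2.3 Inserting a Gaussian component

Let $V$ be an independent GOE or GUE matrix, with density proportional to $e^{-\beta n\operatorname{Tr}V^2/4}$. Given $t=t_n\to0$, obtain $W'$ by applying the real-linear map
$$L=(I-t\Sigma^{-1}/\beta)^{1/2}=I+O(t)$$
to the entries $W_{ij}$, $i<j$, outside $\Omega$. Set
$$H'=A+W',\qquad H^0=H,\qquad H^1=H'+\sqrt tV.$$
For $\theta\in[0,1]$, form $H^\theta=A+W^\theta$ by taking each upper-triangular entry, independently, from $H^1$ with probability $\theta$ and from $H^0$ otherwise. Then $W^\theta$ is admissible with covariance $\Sigma$, and $W'$ is admissible with covariance $\Sigma-tI/\beta$.

Let $b^{(k)}_{ij}$ be the largest difference between corresponding moments of order $k$ of $W^0_{ij}$ and $W^1_{ij}$. Then $b^{(1)}_{ij}=0$ and $b^{(2)}_{ij}\lesssim(t/n)1_\Omega(i,j)$. For $k\ge3$, integrating out $V$ gives
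$$b^{(k)}_{ij}\lesssim t\,\mathbb E|W_{ij}|^k+\sum_{1\le r\le k/2}(t/n)^r\,\mathbb E|W_{ij}|^{k-2r}\lesssim \frac tn\,q^{2-k}.$$
Consequently,
$$\max_i\sum_jb^{(k)}_{ij}\le C_k\,t\,q^{-k/3}\qquad(k\ge2).\tag{2.4}$$

Let $H^\theta_{ij}[s]$ be $H^\theta$ with its $(i,j)$ entry set to $A_{ij}+s$, keeping self-adjointness. Write $|\partial_{ij}^kF|$ for the largest modulus of a $k$-th derivative of $F$ in the real coordinates of that entry. We have
$$\frac d{d\theta}\mathbb EF(H^\theta)=\sum_{i\le j}\mathbb E\big[F(H^\theta_{ij}[W^1_{ij}])-F(H^\theta_{ij}[W^0_{ij}])\big].$$
Let $s_*\prec q^{-1}$ be the largest modulus of an entry of $W^0$ or $W^1$. Taylor's formula gives, for any fixed $k_0$,
$$\Big|\frac d{d\theta}\mathbb EF(H^\theta)\Big|\lesssim\sum_{i\le j}\Big(\sum_{k=2}^{k_0-1}b^{(k)}_{ij}\,\mathbb E|\partial^k_{ij}F(H^\theta_{ij}[0])|+\mathbb E\,s_*^{k_0}\sup_{|s|\le s_*}|\partial^{k_0}_{ij}F(H^\theta_{ij}[s])|\Big).\tag{2.5}$$
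In our applications each derivative of $F$ is deterministically bounded by a power of $n$. We may therefore estimate the right side on an overwhelming event.

Finally, suppose the entries $(i,j)$ and $(j,i)$ are changed by at most $s$, not necessarily in a self-adjoint way. If $s\max_{a,b\in\{i,j\}}|G_{ab}|=o(1)$, the resolvent series converges and the new resolvent is
$$\widetilde G=G-GTG,\qquad T\text{ supported on }\{i,j\}^2,\quad\|T\|\lesssim s.\tag{2.6}$$

## 3. An isotropic local law

**Proposition 3.** Let $\varepsilon>0$ and $\delta=\min(\varepsilon/20,10^{-3})$. For every environment, admissible $W$, $\kappa>0$, and deterministic unit vectors $x,y$,
$$\sup_{z\in\mathcal D(\kappa,n^{-1+\varepsilon})}|G_{xy}-M_{xy}|\prec n^{-\delta}.$$

**Proof.** Let $P(\eta_0)$ denote this assertion on $\mathcal D(\kappa,\eta_0)$, for all admissible $W$ and all $\kappa,x,y$. By a net argument, it suffices to treat each deterministic $z$.

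*Step 1: adding the Gaussian component.* Let $\mathbb E_V$ denote expectation over $V$, and put $w=z+t\mathbb E_Vg^1(z)$. Gaussian integration by parts in $(H'+\sqrt tV-z)G^1=I$ gives
$$\mathbb E_VG^1=G'(w)+tG'(w)\,\mathbb E_V\big[(g^1-\mathbb E_Vg^1)G^1+1_{\beta=1}n^{-1}(G^1)^2\big].$$
Suppose that $G^1_{xy}(z)\prec\Gamma$ and $G'_{xy}(w)\prec\Gamma$ for all deterministic unit $x,y$. The gradient of $G^1_{xy}$ in the standard Gaussian coordinates of $V$ has norm at most $C\sqrt{t/n}\,\|(G^1)^*x\|\|G^1y\|$. The Gaussian $L^p$ Poincaré inequality and the Ward identity give
$$G^1_{xy}-\mathbb E_VG^1_{xy}\prec\Psi:=\sqrt{t/n}\;\Gamma/\eta.$$
The same bound holds for $g^1-\mathbb E_Vg^1$. Using the Ward identity again,
$$G^1_{xy}(z)-G'_{xy}(w)\prec\Psi+\frac{t\Gamma}\eta\Big(\Psi+\frac1{n\eta}\Big).\tag{3.1}$$

*Step 2: removing it.* Put $\Delta^\theta=G^\theta_{xy}-M_{xy}$. Suppose that $t/\eta\lesssim n^{10\delta}$, and that $G^\theta_{xy}\prec n^{10\delta}$ for all $\theta,x,y$. We claim that
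$$\Delta^1\prec n^{-\delta}\quad\Longrightarrow\quad\Delta^0\prec n^{-\delta}.\tag{3.2}$$

Take $F=|\Delta|^p$ with $p$ even. Let $\nu_i=|G^\theta_{xe_i}|+|G^\theta_{e_iy}|$. On an overwhelming event, $s_*\le n^\delta/q$, all resolvent entries between the vectors $x,y,e_1,\dots,e_n$ are at most $n^{11\delta}$, and
$$\sum_i\nu_i^2\lesssim n^{11\delta}/\eta.$$
By (2.6), passing to $H^\theta_{ij}[s]$ with $|s|\le s_*$ increases $\nu_i+\nu_j$ and the entry bound by at most a constant factor. It changes $\Delta^\theta$ by $o(n^{-\delta})$.

A $k$-th derivative of $G_{xy}$ is a sum of products $G_{xa_1}G_{b_1a_2}\cdots G_{b_ky}$ with $a_l,b_l\in\{i,j\}$. It is therefore $O(n^{11\delta(k-1)}(\nu_i^2+\nu_j^2))$. The Leibniz rule gives
$$|\partial_{ij}^kF(H^\theta_{ij}[s])|\lesssim(\nu_i^2+\nu_j^2)\,n^{23\delta k}\,(|\Delta^\theta|+n^{-\delta})^p.\tag{3.3}$$
Insert this in (2.5) and use (2.4). The total coefficient of $(|\Delta^\theta|+n^{-\delta})^p$ in the main terms is at most
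$$C\frac t\eta\,n^{11\delta}\sum_{k\ge2}(n^{23\delta}q^{-1/3})^k\lesssim n^{67\delta-1/6}=o(1).$$
For large $k_0$ the remainder is $O(n^{-\delta p})$. Hence
$$\Big|\frac d{d\theta}\mathbb E|\Delta^\theta|^p\Big|\le C_p\big(\mathbb E|\Delta^\theta|^p+n^{-\delta p}\big).$$
Gronwall's and Markov's inequalities prove (3.2).

*Step 3: the initial scale.* Let $\eta\ge n^{-10\delta}$. In this step only, take $H'=A$, $t=v$ and $H^1=A+\sqrt vV$. The a priori bounds hold trivially with $\Gamma=n^{10\delta}$, and the right side of (3.1) is $O(n^{40\delta-1/2})$.

Taking the trace and the expectation gives $w-vg_A(w)=z+e$ with $|e|\le n^{-1/3}$. By uniqueness, $w=\omega(z+e)$, so $G'(w)=M(z+e)$. Thus $\Delta^1\prec n^{-1/3}$.

The moment bounds (2.4) remain valid, with one exception. For $\beta=2$, the values of $\mathbb EW_{ij}^2$ outside $\Omega$ may differ by $O(1/n)$, although those of $\mathbb E|W_{ij}|^2$ agree. These differences multiply the Wirtinger derivatives $\partial_s^2F$ and $\partial_{\bar s}^2F$. Since
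$$\partial_sG_{xy}=-G_{xi}G_{jy},\qquad\partial_s^2G_{xy}=2G_{xi}G_{ji}G_{jy},$$
these terms, evaluated at $H^\theta$, add to the coefficient in Step 2 at most
$$Cn^{2\delta-1}\sum_{i,j}\big(\nu_i^2\nu_j^2+\nu_i\nu_j|G^\theta_{ij}|\big)\lesssim n^{2\delta-1}(\eta^{-4}+\sqrt n\,\eta^{-3})=o(1).$$
Evaluating at $H^\theta_{ij}[0]$ instead adds $O(n^{91\delta}/q)=o(1)$, by (3.3) with $k=3$. So (3.2) still holds, and $P(n^{-10\delta})$ follows.

*Step 4: induction.* Assume $P(\eta_0)$, where $n^{-1+20\delta}\le\eta_0\le n^{-10\delta}$. Let $n^{-\delta}\eta_0\le\eta\le\eta_0$, and use the construction of Section 2.3 with $t=n^{2\delta}\eta_0$. Then $t/\eta\le n^{3\delta}$ and $n\eta\ge n^{19\delta}$.

Apply $P(\eta_0)$ to $H^\theta$, followed by (H) and polarization. This gives $G^\theta_{xy}(z)\prec n^\delta$, and $\operatorname{Im}g^1(z)\ge cn^{-\delta}$ with overwhelming probability. Hence $|w-z|\prec n^{-7\delta}$, and $\operatorname{Im}w\ge\eta_0$ with overwhelming probability.

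We can therefore apply $P(\eta_0)$ to $H'$ at $w$. Together with (2.2), this gives
$$G'_{xy}(w)-M_{xy}(z)\prec n^{-\delta}.$$
With $\Gamma=n^\delta$ we have $\Psi\le n^{-7\delta}$, so the right side of (3.1) is $O(n^{-3\delta})$. Thus $\Delta^1\prec n^{-\delta}$, and (3.2) proves $P(n^{-\delta}\eta_0)$. A bounded number of iterations completes the proof. ∎

Theorem 1(a) follows from Proposition 3, (2.2), and the inequality $|\langle x,u\rangle|^2\le\eta\operatorname{Im}G_{xx}(\lambda+i\eta)$ with $\eta=n^{-1+\varepsilon/2}$.

We record three further consequences. They hold with overwhelming probability, uniformly over bulk intervals $I$ of length at least $n^{-1+\varepsilon}$.

**(L1)** The empirical spectral law converges to the semicircle law. Thus eigenvalues with bulk indices lie at bulk energies.

**(L2)** $\sum_{\lambda_a\in I}|\langle x,u_a\rangle|^2\le C|I|$ and $\#\{a:\lambda_a\in I\}\le Cn|I|$.

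**(L3)** If $|I|=o(1)$ and $E\in I$, then $\#\{a:\lambda_a\in I\}=(1+o(1))n\rho(E)|I|$. If also $\|Ax\|\to0$, then $\sum_{\lambda_a\in I}|\langle x,u_a\rangle|^2=(1+o(1))\rho(E)|I|$.

For (L3), integrate the imaginary part of the local law over $I$ at height $\eta=n^{-1+\varepsilon/2}$ and use (2.2) and (2.3). The smoothing error is $O(\eta\log n)$ by (L2).

## 4. Eigenvectors in the presence of a small Gaussian component

In Sections 4 and 5, fix
$$\tau=1/100,\qquad t=n^{-1+2\tau}.$$
In this section $\lambda_a,u_a,G$ refer to $H^1=H'+\sqrt tV$, and the eigenvectors carry independent uniform signs or phases.

Given $H'$, the density of $(\lambda,U)$ with respect to Lebesgue measure on $\{\lambda_1<\dots<\lambda_n\}$ times Haar measure is proportional to
$$\prod_{a<b}(\lambda_b-\lambda_a)^\beta\exp\Big(-\frac{\beta n}{4t}\sum_a\lambda_a^2+\Phi\Big),\qquad\Phi=\frac{\beta n}{2t}\sum_a\lambda_a\langle u_a,H'u_a\rangle.\tag{4.1}$$
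Let $\mathcal G=\sigma(H',\lambda)$, and put
$$h_a=\mathbb E[\langle u_a,H'u_a\rangle\mid\mathcal G],\qquad d_a=h_a-\lambda_a.$$

### 4.1 An exact identity

Let $X_{ab}$ be the derivative at $\alpha=0$ along the rotation
$$(u_a,u_b)\mapsto(u_a\cos\alpha+u_b\sin\alpha,\ -u_a\sin\alpha+u_b\cos\alpha).$$
Direct differentiation gives
$$X_{ab}^2\Phi=-\frac{\beta n}t(\lambda_b-\lambda_a)\big(\langle u_b,H'u_b\rangle-\langle u_a,H'u_a\rangle\big).$$
Haar invariance gives $\int X_{ab}^2(e^\Phi)\,dU=0$. Therefore
$$\mathbb E[(X_{ab}\Phi)^2\mid\mathcal G]=\frac{\beta n}t(\lambda_b-\lambda_a)(h_b-h_a).\tag{4.2}$$

The left side measures how much a rotation changes the conditional law of $U$. It is nonnegative, so
$$h_1\le h_2\le\dots\le h_n.$$
This monotonicity lets us bound the right side of (4.2) using only averaged information.

**Lemma 4.** There is $c_0\in(0,\tau)$ such that, with overwhelming probability, for all bulk indices $k$ and all $0\le K\le n^{c_0}$,
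$$|d_k|\le Ct,\qquad h_{k+K}-h_k\le Ctn^{-c_0}.$$

**Proof.** Put $\eta=n^{-1+\tau}$ and $\ell=n\eta$. Consider $z$ with bulk real part and $\eta/2\le\operatorname{Im}z\le\eta$.

Write $V=\sqrt{2/(\beta n)}\sum_\alpha Z_\alpha E_\alpha$, where the $Z_\alpha$ are independent standard Gaussians and the $E_\alpha$ form an orthonormal basis of the self-adjoint matrices. Meyer's inequality [N, §1.5] states that, for a smooth vector field $f$ and $1<p<\infty$,
$$\Big\|\sum_\alpha(Z_\alpha f_\alpha-\partial_\alpha f_\alpha)\Big\|_p\le C_p\big(\|\,|f|\,\|_p+\|\,\|\nabla f\|_{HS}\|_p\big),$$
with $C_p$ independent of the dimension. Apply it, given $H'$, to $f_\alpha=\operatorname{Tr}(E_\alpha G)$. Then
$$|f|\le\|G\|_{HS},\qquad\|\nabla f\|_{HS}\lesssim\sqrt{t/n}\,\|G\|_{HS}^2,\qquad\|G\|_{HS}^2\prec n/\eta.$$
Also
$$\sum_\alpha\operatorname{Tr}(E_\alpha GE_\alpha G)=\tfrac\beta2\big((\operatorname{Tr}G)^2+1_{\beta=1}\operatorname{Tr}G^2\big).$$
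It follows that
$$\sqrt t\operatorname{tr}(VG)+tg^2\prec n^{-1}\sqrt{t/\eta}+t/\ell\lesssim t/\ell.$$
A net makes this uniform in $z$. Apply Proposition 3 and take the conditional expectation given $\mathcal G$. For some $c_0\in(0,\tau)$, with overwhelming probability and uniformly in $z$,
$$\frac1n\sum_a\frac1{\lambda_a-z}=m(z)+O(n^{-c_0}),\qquad\frac1n\sum_a\frac{d_a}{\lambda_a-z}=t\,m(z)^2+O(tn^{-c_0}).\tag{4.3}$$

Let $\varphi(x)=x/(1+x^4)$ and $\psi(x)=x^2/(1+x^6)$. Each has the form $\operatorname{Im}\sum_jc_j(x-\zeta_j)^{-1}$ with $1/2\le\operatorname{Im}\zeta_j\le1$, where $\pi\sum_jc_j$ equals the integral of the function. Write $\varphi_a=\varphi((\lambda_a-\lambda_k)/\eta)$, and define $\psi_a$ likewise. Since $\int\varphi=0$, $\int\psi>0$ and $m$ is Lipschitz, (4.3) gives
$$\sum_a\varphi_a=O(\ell n^{-c_0}),\quad\sum_ad_a\varphi_a=O(t\ell n^{-c_0}),\quad\sum_a\psi_a\asymp\ell,\quad\sum_ad_a\psi_a=O(t\ell).$$
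Moreover $|x|(|\varphi(x)|+\psi(x))\lesssim(1+x^2)^{-1}$, so
$$\sum_a|\lambda_a-\lambda_k|(|\varphi_a|+\psi_a)\lesssim\eta\ell\le t\ell n^{-c_0}.$$

By monotonicity, $(h_a-h_k)\varphi_a\ge0$ for every $a$. Using $h_a-h_k=(\lambda_a-\lambda_k)+d_a-d_k$, we get
$$S:=\sum_a|h_a-h_k||\varphi_a|=\sum_a(h_a-h_k)\varphi_a\lesssim\ell n^{-c_0}(t+|d_k|).$$
Sum the same decomposition against $\psi_a\lesssim|\varphi_a|$. This gives $\ell|d_k|\lesssim t\ell+S$. Hence $|d_k|\lesssim t$ and $S\lesssim t\ell n^{-c_0}$.

By (L3), at least $c\ell$ indices $a\ge k+K$ satisfy $\lambda_a-\lambda_k\in[\eta,2\eta]$. Monotonicity gives $S\gtrsim\ell(h_{k+K}-h_k)$, which finishes the proof. ∎

### 4.2 Gaussianity

**Proposition 5.** If $\|Ax_l\|\to0$ for each $l$, the conclusion of Theorem 1(b) holds for $H^1$.

**Proof.** Divide the indices into consecutive blocks of length $K=\lfloor n^{c_0/10}\rfloor$. Consider the boundedly many blocks $J$ containing some $k_j$. By (L2) and (L3), with overwhelming probability the eigenvalues of such a block span an interval of length $(1+o(1))K/(n\rho(\lambda_{k_j}))$. By (L3) and polarization,
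$$\frac nK\sum_{a\in J}\langle x_l,u_a\rangle\langle u_a,x_{l'}\rangle=\delta_{ll'}+o(1).\tag{4.4}$$

For $a,b\in J$, (4.2) and Lemma 4 give, on an overwhelming $\mathcal G$-measurable event,
$$\mathbb E[(X_{ab}\Phi)^2\mid\mathcal G]\lesssim Kn^{-c_0}.$$
A rotation through angle $\alpha$ changes the conditional density of $U$ in $L^1$ by at most $|\alpha|\,\mathbb E[|X_{ab}\Phi|\mid\mathcal G]$. Multiplying columns by signs or phases leaves the density unchanged.

Every orthogonal or unitary $K\times K$ matrix is a product of diagonal sign or phase matrices and at most $K^2$ real plane rotations. Thus, for every orthogonal or unitary $O$ acting within the chosen blocks,
$$d_{TV}\big(\operatorname{Law}(U\mid\mathcal G),\operatorname{Law}(UO\mid\mathcal G)\big)\lesssim K^2(Kn^{-c_0})^{1/2}\le n^{-c_0/4}.$$

We may therefore replace $U$ by $UO$, where the blocks of $O$ are independent Haar matrices, independent of everything else. Now condition on $U$. By (4.4), the vectors $\sqrt{n/K}\,(\langle x_l,u_a\rangle)_{a\in J}$ are asymptotically orthonormal. The claim follows from Haar invariance and the classical fact that a fixed corner of a Haar matrix of size $K\to\infty$, multiplied by $\sqrt K$, converges to independent standard Gaussians. ∎

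### 4.3 Level repulsion

**Lemma 6.** For bulk indices $k$, $\ \mathbb E(\lambda_{k+1}-\lambda_k)^{-1}\le n^{1+o(1)}$.

**Proof.** Integrate by parts in $\lambda$ in (4.1), using the bounded Lipschitz vector field
$$Y_a=1_{a>k}\big(1-n(\lambda_a-\lambda_{k+1})\big)_+.$$
The density vanishes on the boundary, so
$$\mathbb E\Big[\sum_a\partial_aY_a+\beta\sum_{a<b}\frac{Y_b-Y_a}{\lambda_b-\lambda_a}+\frac{\beta n}{2t}\sum_aY_ad_a\Big]=0.$$
The pairs with $a\le k$ contribute nonnegative terms, one of which is $(\lambda_{k+1}-\lambda_k)^{-1}$.

By (L2), the number of nonzero $Y_a$ is $\prec1$. Hence the first sum is $\prec n$, and by Lemma 4 so is the last term. A pair $k<a<b$ contributes only if $Y_a\ne0$, and then at most $\min(n,(\lambda_b-\lambda_a)^{-1})$ in absolute value. By (L2), these contributions also sum to $\prec n$.

All the terms just bounded have polynomially bounded moments, since $|d_a|\le\mathbb E[\|V\|\mid\mathcal G]$. Taking expectations proves the lemma. ∎

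Define
$$Q_k=n^{-2}\sum_{a\ne k}(\lambda_a-\lambda_k)^{-2}.$$
By Lemma 6, both gaps adjacent to $\lambda_k$ exceed $n^{-1-\tau/2}$ with probability tending to one. With (L2), this gives
$$\mathbb P\big(Q_k(H^1)\le n^{2\tau}/2\big)\to1.\tag{4.5}$$

## 5. Proof of Theorem 1(b) and (c)

Suppose a smooth function $F$ has polynomially bounded derivatives and satisfies, for each $k\ge1$ and uniformly in $\theta$,
$$\max_{i,j}\sup_{|s|\le n^\tau/q}|\partial_{ij}^kF(H^\theta_{ij}[s])|\prec n^{2\tau k}.\tag{5.1}$$
Then (2.4) and (2.5), with $k_0$ large, give
$$|\mathbb EF(H^1)-\mathbb EF(H^0)|\le n^{6\tau-1/6+o(1)}\to0.\tag{5.2}$$

By (2.6) and Weyl's inequality, (L1) and (L2) hold simultaneously for all the matrices in (5.1), with $x$ any coordinate vector or any $x_l$. Let $z$ have bulk real part and distance at least $d$ from the spectrum, where $d\le1/n$. A dyadic decomposition of the spectral sums gives, for such vectors and uniformly in $z$ and $d$,
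$$G_{xy}(z)\prec(nd)^{-1},\qquad(G^2)_{xy}(z)\prec(nd^2)^{-1}.\tag{5.3}$$

### Eigenvectors

Let $P_k=u_ku_k^*$. Choose a smooth $\chi$ with values in $[0,1]$, equal to 1 on $[0,1/2]$ and to 0 on $[1,\infty)$. For a smooth bounded $\Theta$ with bounded derivatives, put
$$F=\Theta\big((n\langle x_l,P_{k_j}x_{l'}\rangle)_{j,l,l'}\big)\prod_j\chi(n^{-2\tau}Q_{k_j}).$$
This function is smooth, because it vanishes near every matrix at which some $\lambda_{k_j}$ is multiple.

We check (5.1) at a point of its support. For $k=k_j$, the eigenvalue $\lambda_k$ is at distance at least $d=n^{-1-\tau}$ from the others. On the annulus $d/4\le|z-\lambda_k|\le d/2$, (5.3) gives $G_{xy}\prec n^\tau$ and $(G^2)_{xy}\prec n^{1+2\tau}$.

Perturb the real coordinates of one entry within a complex polydisc of radius $n^{-2\tau}$. By (2.6), the resolvent still exists on the annulus and satisfies
$$\widetilde G_{xy}\prec n^\tau,\qquad\operatorname{Tr}\widetilde G\prec n^{1+\tau}.$$
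Exactly one eigenvalue $\widetilde\lambda_k$ therefore remains inside the inner circle. Integrating over the outer circle gives the analytic continuations
$$\widetilde P_k=-\frac1{2\pi i}\oint\widetilde G(z)\,dz,\qquad\widetilde Q_k=\frac1{2\pi i\,n^2}\oint\frac{\operatorname{Tr}\widetilde G(z)}{(z-\widetilde\lambda_k)^2}\,dz.$$
Thus $n\langle x_l,\widetilde P_kx_{l'}\rangle\prec1$ and $n^{-2\tau}\widetilde Q_k\prec1$ on the polydisc. Cauchy's estimates prove (5.1). The same argument, with the trivial resolvent bound and a polydisc of radius $cd$, gives the deterministic polynomial bounds.

Taking $\Theta=1$ in (5.2) and using (4.5) shows that the product of cutoffs tends to 1 in probability for $H^0$ as well. In particular, the $\lambda_{k_j}$ are simple with probability tending to one. Taking general $\Theta$ shows that the projection entries have the same limit law for $H^0$ and $H^1$.

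After averaging over signs or phases, a bounded continuous function of the overlaps is a bounded continuous function of these projection entries. Proposition 5 and Section 2.1 now prove Theorem 1(b).

### Eigenvalues

By approximation, it suffices to treat products of smooth compactly supported functions of one variable. The statistic in (c) is then a polynomial in finitely many variables
$$N_f=\operatorname{Tr}f(n(H-E)),\qquad f\in C_c^\infty(\mathbb R).$$
By (L2), $N_f\prec1$.

A $k$-th entry derivative of $\operatorname{Tr}G$ is a sum of products of one entry of $G^2$ and $k-1$ entries of $G$. At $|\operatorname{Im}z|=y/n$ with $0<y\le1$, it is $\prec ny^{-k-1}$ by (5.3). Use the Helffer–Sjöstrand formula with a compactly supported extension of $f$ satisfying $|\bar\partial\widetilde f(x+iy)|\lesssim|y|^{k+1}$. This gives $\partial_{ij}^kN_f\prec1$, and the trivial resolvent bound gives deterministic polynomial bounds. Hence (5.2) applies, and it remains to prove (c) for $H^1$.

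We use the following special case of [LSY, Theorem 2.2]. The complex case is covered by the remark following that theorem.

> Let $H'$ be deterministic with $\|H'\|\le n^C$. Suppose that $c\le\operatorname{Im}g'(E'+i\eta)\le C$ for $|E'-E|\le n^{-1/4}$ and $n^{-1+\tau}\le\eta\le10$. Let $\rho_t$ be the density of the free convolution of its spectral law with the semicircle law of variance $t=n^{-1+2\tau}$. Then the correlation functions of $H'+\sqrt tV$ at $E$, rescaled by $n\rho_t(E)$, converge vaguely to the GOE, respectively GUE, bulk limits.

Proposition 3 verifies the hypothesis on $g'$ with overwhelming probability. It also shows that, for $z=E+i\eta$ with $0<\eta\le t$, the map $\mu\mapsto g'(z+t\mu)$ sends a closed disc of radius $o(1)$ about $m_{sc}(E)$ into itself. Its fixed point is the Stieltjes transform of the free convolution. Hence $\rho_t(E)\to\rho(E)$.

Finally, $\|W'\|\le n$ with overwhelming probability, and (2.1) gives $\mathbb P(\|A\|>n^D)\lesssim n^{1-2D}$. The $k$-point statistic is always $O(n^k)$. For large $D$, all the exceptional events, including those of Section 2.1, therefore contribute $o(1)$. This proves Theorem 1(c). ∎

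## 6. Global fluctuations

From now on $H$ is the original Wigner matrix, without conditioning.

### 6.1 Preliminaries

Let $\pi$ be an independent uniform permutation. For $y\in\mathbb R^n$ with zero sum, put $S_y(s)=\sum_{i\le ns}y_{\pi(i)}$. We use two classical facts.

**(S1)** For $p\ge2$, $\ \|\sup_s|S_y(s)|\|_p\le C_p\|y\|$.

**(S2)** Suppose finitely many zero-sum vectors satisfy $\|y^l\|_\infty\to0$ and $\langle y^l,y^{l'}\rangle\to C_{ll'}$. Then the $S_{y^l}$ converge jointly to continuous centered Gaussian processes with covariance $(s\wedge s'-ss')C_{ll'}$.

For (S1), note that $(n-k)^{-1}\sum_{i\le k}y_{\pi(i)}$ is a martingale. Doob's inequality and time reversal reduce the claim to the sum with $k=\lfloor n/2\rfloor$. By Jensen's inequality, its $L^p$ norm is at most that of $\sum_{i\le k}(y_{\pi(i)}-y_{\pi(k+i)})$. Random swaps within pairs and Khintchine's inequality finish the proof. Fact (S2) follows from Hoeffding's combinatorial central limit theorem [Ho], with tightness from [Bil, Theorem 24.1].

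Define $D(z)=(G_{ii}-g)_{i\le n}$. Let $G^{(i)},g^{(i)},D^{(i)}$ be the corresponding objects for the minor without row and column $i$, where $g^{(i)}$ is the average of its $n-1$ diagonal resolvent entries. After padding with zeros, $G-G^{(i)}=Ge_ie_i^*G/G_{ii}$ has rank one and norm at most $1/\eta$. Hence
$$|g-g^{(i)}|\lesssim(n\eta)^{-1},\qquad\big|\|D\|-\|D^{(i)}\|\big|\lesssim\eta^{-1}.\tag{6.1}$$

With all sums omitting the index $i$, put
$$r_i=\sum_k|H_{ik}|^2,\qquad T_i=\sum_k(|H_{ik}|^2-1/n)D_k^{(i)},\qquad O_i=\sum_{k\ne l}H_{ik}G_{kl}^{(i)}H_{li}.$$
Let $w=z+g$. Schur's formula reads
$$G_{ii}^{-1}=-w+\epsilon_i,\qquad\epsilon_i=H_{ii}-g^{(i)}(r_i-1)-T_i-O_i+g-g^{(i)}.\tag{6.2}$$
Set
$$a_i=G_{ii}+1/w=\epsilon_iG_{ii}/w.$$
The vector $D$ is the orthogonal projection of $a$ onto the zero-sum vectors, so $\|D\|\le\|a\|$.

### 6.2 A uniform estimate, including the edges

Assume $\mu_4<\infty$ through Section 6.4. Let $\mathcal R=\{|E|\le3,\ n^{-0.52}\le\eta\le1\}$.

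**Lemma 7.** For each $R\ge1$, with probability at least $1-C/R-o(1)$, throughout $\mathcal R$,
$$\|D(z)\|\le C\sqrt R\,\eta^{-0.95},\qquad\|(G_{ii}(z))_i\|\le C\sqrt n.$$

**Proof.** *Probabilistic bounds.* Cover $\mathcal R$ by squares $[j\eta,(j+1)\eta]\times[\eta,2\eta]$ with dyadic $\eta\le1/2$. For each square define
$$\widehat O_i=\sup\frac{|O_i(z)|}{\|G^{(i)}(z)\|_{HS}},\qquad\widehat T_i=\sup\frac{|T_i(z)|}{1+\|D^{(i)}(z)\|},$$
with suprema over that square. We claim that
$$\mathbb E\widehat O_i^4\lesssim n^{-4},\qquad\mathbb E\widehat T_i^2\lesssim n^{-2}\log n.\tag{6.3}$$

Condition on the minor. The fourth moment bound for off-diagonal quadratic forms gives $\mathbb E|O_i|^4\lesssim n^{-4}\|G^{(i)}\|_{HS}^4$ at each $z$. Apply Cauchy's formula on the circle of radius $\eta$ about the center of the square. On that disc $\|G^{(i)}\|_{HS}$ varies by a bounded factor. This proves the first bound.

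For the second, a Taylor polynomial of degree $O(\log n)$ approximates $D^{(i)}(z)$ on the square within $n^{-10}$. Its values lie in a subspace of dimension $O(\log n)$ determined by the minor. The vector $(|H_{ik}|^2-1/n)_k$ has covariance $(\mu_4-1)n^{-2}I$. Its projection on that subspace therefore has expected squared norm $O(n^{-2}\log n)$. This proves (6.3).

There are $O(1/\eta)$ squares at each scale, and $\mathbb E(\sum_i\widehat O_i^2)^2\lesssim n^{-2}$. By Markov's inequality and a union bound, with probability at least $1-C/R-o(1)$ every square satisfies
$$\sum_i\widehat O_i^2\le\frac{R\,\eta^{-0.6}}n,\qquad\sum_i\big(n^2\widehat T_i^2+n^4\widehat O_i^4\big)\le\frac{n^{1.005}}\eta.\tag{6.4}$$

Put $b_i=|H_{ii}|+|r_i-1|$. The variables $nb_1^2$ are uniformly integrable, because $\xi_{11}$ and $|\xi|^2$ have finite variance. We may therefore also assume that $\|b\|^2\le R$ and $\max_ib_i=o(1)$.

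*Deterministic induction.* Let $\eta_1=n^{-0.32}$. We show by descending through the dyadic scales that
$$\tfrac16\le|w|\le6,\qquad\text{and}\qquad\max_i|G_{ii}|\le24\ \text{ when }\operatorname{Im}z\ge\eta_1.\tag{6.5}$$
This is clear at height 1. Suppose it holds at heights at least $2\eta$, and take $z\in\mathcal R$ at height in $[\eta,2\eta]$. By (H),
$$\tfrac1{12}\le|w|\le12,\qquad\max_i|G_{ii}|\le\Gamma:=48(1+\eta_1/\eta).$$
In particular $g$ and $g^{(i)}$ are bounded, and $\|G^{(i)}\|_{HS}^2\lesssim n/\eta$.

Write $\vartheta=n^{-0.995}/\eta$. From (6.1) and (6.4),
$$\sum_i|O_i|^2\lesssim R\eta^{-1.6},\qquad\sum_i(|T_i|^2+|O_i|^4)\lesssim\vartheta(\|a\|^2+\eta^{-2}).$$

Call $i$ *bad* if $|\epsilon_i|>1/24$. A bad index has $|T_i|+|O_i|\ge1/25$, so there are $O(\vartheta(\|a\|^2+\eta^{-2}))$ bad indices. For these, $|a_i|\lesssim\Gamma$. For all other indices, (6.2) gives $|G_{ii}|\le24$ and $|a_i|\lesssim|\epsilon_i|$. Therefore
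$$\|a\|^2\lesssim R\eta^{-1.6}+\Gamma^2\vartheta(\|a\|^2+\eta^{-2}).$$
Since $\eta\gtrsim n^{-0.52}$, we have $\Gamma^2\vartheta\lesssim n^{-0.075}\lesssim\eta^{0.1}$. Absorbing the term containing $\|a\|^2$ gives
$$\|a\|^2\lesssim R\eta^{-1.9}.\tag{6.6}$$

If $\eta\ge\eta_1/2$, the number of bad indices is now $O(Rn^{-0.035})$, so there are none. Also
$$|w+1/w-z|=\Big|\frac1n\sum_ia_i\Big|\le\frac{\|a\|}{\sqrt n}\lesssim\sqrt R\,n^{-0.006}.$$
As $|z|\le\sqrt{10}$, this implies $1/6\le|w|\le6$ and closes the induction. The lemma follows from (6.5) and (6.6). ∎

### 6.3 The covariance

Let $p_0=1$, $p_1=x$, $p_2=x^2-1,\dots$ be the orthonormal polynomials of $\rho$, and let $\alpha_k(f)=\int fp_k\rho$. Define a bounded bilinear form on $L^2(\rho)$ by
$$\mathcal C(f,\tilde f)=\sigma^2\alpha_1(f)\alpha_1(\tilde f)+(\mu_4-1)\alpha_2(f)\alpha_2(\tilde f)+\frac2\beta\sum_{k\ge3}\alpha_k(f)\alpha_k(\tilde f).$$
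Write $f_z(x)=(x-z)^{-1}$.

**Lemma 8.** For fixed nonreal $z,z'$,
$$\sum_iD_i(z)D_i(z')\to\mathcal C(f_z,f_{z'})\ \text{ in }L^1,\qquad\mathbb E\|D(z)\|_\infty^2\to0.$$
For each fixed $\eta>0$, also $\mathbb E\|D(E+iy)\|^2\le C_\eta y^{-4}$ for all $y\ge\eta$.

**Proof.** At heights $y\ge\eta$, the trivial resolvent bound in (6.2) gives $\mathbb E\|\epsilon\|^2\le C_\eta$. Since $|a_i|\le|\epsilon_i|/y^2$, the last assertion follows. Together with (6.1), it implies $n\mathbb E|T_1|^2\to0$ at fixed $z$.

Fix an integer $J$, and let $\widetilde G$ be the resolvent with the first $J$ rows and columns removed. For $i\le J$ put
$$X_i(z)=\sqrt n\Big(H_{ii}-m_{sc}(z)\sum_{k>J}(|H_{ik}|^2-1/n)-\sum_{k,l>J,\ k\ne l}H_{ik}\widetilde G_{kl}H_{li}\Big).$$
We have $\|G^{(i)}-\widetilde G\|_{HS}=O(1)$. Also $g^{(i)}$ is bounded, independent of $r_i$, and converges to $m_{sc}$ in probability. Hence $\sqrt n\epsilon_i-X_i\to0$ in $L^2$.

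The variables $|X_i|^2$ are uniformly integrable. Indeed, the three terms of $X_i$ are a fixed $L^2$ variable, a normalized i.i.d. sum of finite variance, and a variable bounded in $L^4$.

Given the minor, $X_1,\dots,X_J$ are i.i.d. and centered, and their three terms are uncorrelated. Put $\zeta=m_{sc}(z)m_{sc}(z')$. In probability,
$$\operatorname{tr}\widetilde G(z)\widetilde G(z')\to\frac\zeta{1-\zeta},\qquad\frac1n\sum_k\widetilde G_{kk}(z)\widetilde G_{kk}(z')\to\zeta.$$
The first limit follows from the semicircle law, and the second from the bound on $D$. Thus the conditional expectation of $X_i(z)X_i(z')$ tends to
$$c_*=\sigma^2+(\mu_4-1)\zeta+\frac2\beta\,\frac{\zeta^2}{1-\zeta}.$$

The variables $Z_i=n\epsilon_i(z)\epsilon_i(z')$ are exchangeable. By convexity,
$$\mathbb E\Big|\frac1n\sum_{i\le n}Z_i-c_*\Big|\le\mathbb E\Big|\frac1J\sum_{i\le J}Z_i-c_*\Big|.$$
Let $n\to\infty$ and then $J\to\infty$. The right side tends to zero by conditional independence and uniform integrability. The same argument in $L^2$, applied to $\sqrt n\epsilon_i$, gives $n^{-1/2}\sum_i\epsilon_i\to0$. Uniform integrability also gives $\mathbb E\|\epsilon\|_\infty^2\to0$.

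Finally, $G_{11}/w$ is bounded and tends to $-m_{sc}^2$ in probability. It follows that $\mathbb E\|D+m_{sc}^2\epsilon\|^2\to0$, so the required limit is $\zeta^2c_*$. This equals $\mathcal C(f_z,f_{z'})$, because $\alpha_k(f_z)=-(-m_{sc}(z))^{k+1}$. ∎

### 6.4 Proof of Theorem 2(a)

Since $\mu_4$ and $\sigma^2$ are finite, the extreme eigenvalues converge to $\pm2$ [BS, §5.1]. With the semicircle law, this gives
$$\max_k|\lambda_k-\gamma_{k/n}|\to0\quad\text{in probability}.\tag{6.7}$$
By [TV3, Theorems 1.3 and 5.1], a real symmetric or Hermitian matrix with independent entries and a fixed nondegenerate off-diagonal law has simple spectrum with probability tending to one.

For a real function $f$, write $y[f]=(f(H)_{ii}-\operatorname{tr}f(H))_i$. Put
$$\phi_{E,\eta}(x)=\frac12-\frac1\pi\arctan\frac{x-E}\eta,\qquad Y(E)=y[1_{(-\infty,E]}],\qquad Y(E,\eta)=y[\phi_{E,\eta}].$$
When the spectrum is simple,
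$$B_n(s,t)=\sqrt{\beta/2}\sum_{i\le ns}Y_i(\lambda_{\lfloor nt\rfloor}),\qquad\lambda_0:=\lambda_1-1/n.\tag{6.8}$$
By permutation invariance, $\sum_{i\le ns}Y_i(E)$ has the same law as $S_{Y(E)}(s)$, as a process and jointly with the eigenvalues. We study the latter process on $[0,1]\times[-3,3]$.

We have
$$Y(E,\eta)=-\frac1\pi\int_\eta^\infty\operatorname{Re}D(E+iy)\,dy,\qquad\partial_EY(E,\eta)=\frac1\pi\operatorname{Im}D(E+i\eta).\tag{6.9}$$
Lemma 8 and dominated convergence show that any fixed finite family of vectors $Y(E,\eta)$ satisfies the hypotheses of (S2) in probability. The limiting Gram matrix has entries $\mathcal C(\phi_{E,\eta},\phi_{E',\eta'})$.

It remains to remove the smoothing uniformly. Let
$$Y^l(E)=Y(2^{-l}\lfloor2^lE\rfloor,2^{-l}),$$
and let $l_*$ be the largest $l$ with $2^{-l}\ge n^{-0.52}$. Work on the event of Lemma 7, intersected with $\{\|H\|\le3\}$. By (6.9), for $l<l_*$ and $|E-E'|\le2^{-l}$,
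$$\|Y^{l+1}(E)-Y^l(E)\|+\|Y^l(E')-Y^l(E)\|\le C_R2^{-l/20}.\tag{6.10}$$
These differences take only $O(2^l)$ values as $E,E'$ vary.

At the last scale $\eta=2^{-l_*}$, we have $Y(E)-Y^{l_*}(E)=y[f]$, where for $|x|\le3$
$$|f(x)|\lesssim\frac\eta{\eta+|x-E|}\lesssim\eta\sum_{j=0}^{l_*}\operatorname{Im}\frac1{x-E-i2^{-j}}.$$
The second bound in Lemma 7 gives
$$\|Y(E)-Y^{l_*}(E)\|\lesssim n^{-0.02}\log n.$$
This difference takes $O(n)$ values.

Condition on $H$ and apply (S1) with $p=100$, bounding each maximum by an $\ell^p$ sum. For fixed $l$,
$$\Big\|\sup_{s,E}|S_{Y(E)}(s)-S_{Y^l(E)}(s)|\Big\|_{100}\le C_R\sum_{j\ge l}2^{j/100-j/20}+Cn^{-0.01}\log n\le C_R'2^{-l/25}+o(1).$$
By (6.10), the same bound holds for the supremum of $|S_{Y^l(E)}(s)-S_{Y^l(E')}(s)|$ over $s$ and $|E-E'|\le2^{-l}$.

For fixed $l$, (S2) gives joint convergence of the finitely many processes $S_{Y^l(E)}$ to continuous limits. Let $n$, then $l$, then $R$ tend to infinity. The preceding estimates show that $S_{Y(E)}(s)$ is asymptotically uniformly equicontinuous in probability. Since $\mathcal C$ is continuous on $L^2(\rho)$, they also show that its finite-dimensional laws converge to centered Gaussian laws with covariance
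$$(s\wedge s'-ss')\,\mathcal C(1_{(-\infty,E]},1_{(-\infty,E']}).$$
Hence the process converges to a continuous Gaussian field. By (6.7) and (6.8), so does $B_n$, with $E=\gamma_t$.

For $f=1_{(-\infty,\gamma_t]}$, direct integration gives $\alpha_1(f)=-A_1(t)$ and $\alpha_2(f)=-A_2(t)$. Parseval's identity, together with $1+2/\beta=4-\beta$, gives the stated kernel $\mathcal K$. ∎

### 6.5 Proof of Theorem 2(b)

Suppose $\mu_4=\infty$, and take $z=i$. We first show that $\|D\|\to\infty$ in probability.

Suppose not. By (6.1) and the semicircle law, there are $c,C>0$ such that, along a subsequence, the event
$$\mathcal E=\{\|D^{(1)}\|\le C,\ |g^{(1)}|\ge c\}$$
has probability at least $c$. On $\mathcal E$ we have $\|D\|\le C'$. Exchangeability gives
$$\mathbb E\big[|D_1|^2;\ \|D\|\le C'\big]\le C'^2/n.$$
Thus $G_{11}=g^{(1)}+O_{\mathbb P}(n^{-1/2})$ on $\mathcal E$.

Conditionally on the minor, on $\mathcal E$ we have
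$$\mathbb E|T_1|\le2\|D^{(1)}\|_1/n\lesssim n^{-1/2},\qquad\mathbb E|O_1|^2\lesssim1/n.$$
Both estimates use only second moments. Equation (6.2) now gives
$$r_1=-\frac{z+1/g^{(1)}}{g^{(1)}}+O_{\mathbb P}(n^{-1/2})\quad\text{on }\mathcal E.$$
Since $r_1$ is independent of the minor, there is a fixed $R$ such that, along the subsequence,
$$\sup_x\mathbb P(|nr_1-x|\le R\sqrt n)\ge c/2.$$

But $nr_1$ is a sum of $n-1$ independent copies of $|\xi|^2$. Let $X$ be the difference of two such copies. Esseen's concentration inequality [P, Chapter 2] bounds the last supremum by
$$CR\,\big(\mathbb E\min(X^2,R^2n)\big)^{-1/2}.$$
This tends to zero because $\mathbb EX^2=\infty$, a contradiction.

Let $y$ be whichever of $\operatorname{Re}D$ and $\operatorname{Im}D$ has the larger norm. Then $\|y\|\to\infty$ in probability, while $\|y\|_\infty\le2$. Apply (S2) to $y/\|y\|$ and use permutation invariance. This gives $|\sum_{j\le n/2}D_j|\to\infty$ in probability.

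On the other hand, for any choice of eigenvectors,
$$\sum_{j\le n/2}D_j=\sqrt{2/\beta}\sum_kf_z(\lambda_k)\Big(B_n\big(\tfrac12,\tfrac kn\big)-B_n\big(\tfrac12,\tfrac{k-1}n\big)\Big).$$
Since $f_z$ has bounded variation, summation by parts bounds this by $C\sup|B_n|$. This proves (b).

The final assertion of Theorem 2 follows from (a), (b), and the linear independence of $A_1$ and $A_2$. ∎
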